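\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cU{\mathcal{U}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cC{\mathcal{C}}
\def\ep{\varepsilon}

\begin{document}

\baselineskip=15pt
\begin{center}
{\LARGE \textbf{Variations of points on abelian varieties\\[0.3cm] and parametrizations by nested radicals}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip1cm \hfill
\begin{minipage}{13.5cm}
{\bf Abstract}
\bigskip

We prove that, for every $\ell$, a very general complex abelian variety of sufficiently large dimension receives no non-constant map from a solvable covering of the projective line of derived length at most $\ell$. The degree and the branch points of the covering are arbitrary. The same holds for very general Jacobians, which settles the bounded depth case of Zariski's problem on uniformization by radicals in a strong form. We also prove that the generic abelian variety of large dimension has only finitely many points over the maximal $\ell$-step solvable extension of its field of definition. Thus the analogue of the Frey--Jarden question for finitely generated fields has a negative answer at every level of the derived series. Both results follow from the absence of zero divisors among infinitesimal invariants of low degree.
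\end{minipage}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Zariski \cite{zar} proved that a general curve of genus greater than 6 has no map to $\PP^1$ with solvable monodromy. He then asked whether such a curve could still be parametrized by radicals in a many-to-one way, that is, dominated by a solvable covering of $\PP^1$, and he considered this unlikely. His count of branch points does not apply to the second question, because the genus of the dominating curve is not bounded. Pirola and Schlesinger \cite{ps} showed that the two kinds of parametrization are indeed different.

One can ask the same about curves on an abelian variety. Pirola \cite{pir} proved that a very general abelian variety of dimension at least 3 contains no hyperelliptic curve. Voisin \cite{voi1} and Martin \cite{mar} excluded, in large dimension, coverings of $\PP^1$ of any given degree. These results do not control radicals. A formula with a single layer of radicals may contain any number of roots of any orders, so its degree is unbounded.

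We bound only the depth of nesting. For a field $L$ let $L^{(0)}=L$, and let $L^{(\ell+1)}$ be the maximal abelian extension of $L^{(\ell)}$. Thus $\C(t)^{(\ell)}$ consists of the algebraic functions which can be written with radicals nested at most $\ell$ deep. A connected Galois covering of smooth projective curves is called $\ell$-step solvable if its group has derived length at most $\ell$. Put
\begin{equation}\label{gl}
\gamma(k)=2^k(k+2)^{k-1}+k^2+6k+4,\qquad g_\ell=\gamma(2^{\ell-1}),
\end{equation}
so that $g_1=13$, $g_2=36$, $g_3=3500$.

\textit{Our first result is that a very general principally polarized abelian variety of dimension $g\geq g_\ell$ receives no non-constant map from an $\ell$-step solvable covering of $\PP^1$, see Proposition 6.1.}

Here $\PP^1$ may be replaced by any fixed curve, or by the members of any fixed family with at most $g-g_\ell$ parameters. The statement about coverings of $\PP^1$ passes to very general Jacobians of large dimension (Proposition 6.2). This confirms Zariski's expectation for each bounded depth and all large genera.

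There is a parallel arithmetic problem. Frey and Jarden \cite{fj} showed that a nonzero abelian variety over an infinite finitely generated field acquires infinite rank over many large algebraic extensions. They asked whether, over a number field, the maximal abelian extension is already large enough. Positive results are usually obtained from abelian coverings of $\PP^1$ mapping to the variety, see \cite{pet} and the survey \cite{il}. The question makes sense over every infinite finitely generated field $L$, and it becomes weaker when $L^{(1)}$ is replaced by $L^{(\ell)}$. Over function fields, finiteness of the rank modulo the constant part was recently proved for abelian extensions with a fixed branch locus \cite{unr}. We impose no condition on ramification.

\textit{Our second result is that the generic principally polarized abelian variety of dimension $g\geq g_\ell$, defined over the function field $K$ of the moduli space with level 3 structure, has only finitely many points over $K^{(\ell)}$, see Proposition 7.1.}

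Examples with the same property over $\Q(t_1,...,t_n)$ and over $\C(t)$ follow (Proposition 7.2).

The proofs use the variation of a point with the complex structure of the abelian variety. To a linear combination $w$ of tensor products of $k$ points we attach a $k$-form $\delta w$, defined along the deformations which preserve $k$ chosen holomorphic differentials. This is an infinitesimal invariant of the kind introduced by Manin \cite{man}, Mumford \cite{mum}, Griffiths and Green \cite{gre}. If an abelian group acts on $w$ by a character, then it fixes $\bar w\otimes w$. We can therefore descend one floor of a radical tower, whatever its degree, by doubling $k$. At the bottom of the tower the invariant has to be trivial. The difficulty is to show that it does not become zero on the way.

\textit{Our third result is that for tensors $w,w'$ of degree $k$ and $g\geq\gamma(k)$, the conditions $\delta w\ne0$ and $\delta w'\neq0$ imply $\delta(w\otimes w')\neq0$, see Proposition 5.1.}

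The closest earlier statement is Voisin's theorem \cite{voi2} that on a very general abelian variety of dimension at least 4 the Pontryagin square of $\{x\}-\{0\}$ vanishes only for torsion points $x$. The specialization to varieties isogenous to products, used in Section 3, comes from \cite{pir,voi1}.

Our bound on $g$ grows with $\ell$, so we do not solve Zariski's problem for unbounded depth. We also say nothing about the original question of Frey and Jarden over number fields.

The paper is arranged as follows. Section 2 defines $\delta w$ and an associated cohomology class $\ep(w)$. Section 3 shows that $\delta w\neq 0$ implies $\delta\bar w\ne0$ and $\ep(w)\ne0$. In Section 4 we recover $\ep(w)$ from the values of $\delta w$ on a few tangent directions, which can be chosen with much freedom. Section 5 contains the product theorem and the descent. Sections 6 and 7 give the applications to coverings and to Mordell--Weil groups.

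\section{Points of the universal abelian variety and their variations}

Varieties are complex, quasi-projective and irreducible, with the exception of fibres and their sections. Bundles and coherent cohomology are algebraic. We omit the symbols of pull-back for bundles. Throughout, $g\geq3$ and $k,\ell\geq1$.

Let $\cA$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a symplectic level 3 structure. Let $\cU\to\cA$ be the universal family, $K=\C(\cA)$, and $A/K$ the generic fibre. Denote by $V$ the bundle on $\cA$ of holomorphic 1-forms on the fibres.

A symplectic basis of rational homology gives a period matrix $\tau$ and a coordinate $z\in\C^g$ on the fibres, defined up to $p+\tau q$ with constant rational vectors $p,q$. The forms $dz_1,...,dz_g$ give a frame of $V$. A change of basis acts by $\tilde\tau=(a\tau+b)J^{-1}$, $\tilde z=J^{-t}z$, where $J=c\tau+d$. Hence
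$$d\tilde\tau=J^{-t}\,d\tau\,J^{-1},\qquad d\tilde z=J^{-t}(dz-d\tau\,c^t\tilde z).$$
The first formula says that $\theta=d\tau$ identifies the tangent bundle of $\cA$ with the bundle $S^2V^*$ of symmetric maps $V\to V^*$. By the second, $dz$ is a $V^*$-valued 1-form on $\cU$, well defined modulo the forms $\theta s$, where $s$ is a local section of $V$. For $e,e'\in V^*$ we write $e\cdot e'$ for the symmetric map $v\mapsto e'(v)e+e(v)e'$.

Let $F$ be a finitely generated extension of $K$. A \textit{model} of $F$ is a smooth variety $B$ over $\cA$ with function field $F$. It is \textit{projective} if $B\to\cA$ is projective; such models exist by resolution of singularities. Write $T$ for the tangent bundle of $B$, write $\theta:T\to S^2V^*$ for the differential of $B\to\cA$, and let $B^\circ$ be the open set where $\theta$ is surjective. By Weil's extension theorem \cite{blr}, each $P\in A(F)$ is a morphism $B\to\cU$. Locally it is given by $z=\nu$, where $\nu$ is a holomorphic vector function.

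{\bf Proposition 2.1.} There are a Zariski open covering $\{U_\alpha\}$ of $B$ and regular $V^*$-valued 1-forms $f_\alpha$ on $U_\alpha$ such that $f_\alpha\equiv d\nu$ modulo $\theta V$ and
\begin{equation}\label{coc}
f_\beta-f_\alpha=\theta s_{\alpha\beta}
\end{equation}
for regular sections $s_{\alpha\beta}$ of $V$. The class $\ep(P)=[s_{\alpha\beta}]\in H^1(B,V)$ is additive in $P$. If $\nu=p+\tau q$ with real functions $p,q$, then $\ep(P)$ is represented up to sign by the Dolbeault form $\bar\partial q$.

{\bf Proof.} Local splittings of $\Omega^1_\cU\to\Omega^1_{\cU/\cA}=V$, taken modulo $\theta V$, form an algebraic torsor on $\cU$ under the bundle $\mathcal Q=(V^*\otimes\Omega^1_\cA)/\theta V$. The form $dz$ is a holomorphic section of it. So the torsor is trivial on each fibre, and hence over each affine open subset of $\cA$. Along the zero section $dz$ is algebraic, being the splitting defined by that section. Choose an algebraic section of the torsor which agrees with $dz$ there. The difference is a holomorphic section of $\mathcal Q$, constant on the fibres, and so it is zero. Lifting the section locally and pulling back by $P$ gives the $f_\alpha$.

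The map of sheaves $\theta:V\to V^*\otimes\Omega^1_B$ is injective. The $f_\alpha$ define a section of its cokernel which is additive in $P$, because $d\nu$ is. The class $\ep(P)$ is its image under the connecting homomorphism.

Finally, $f^\infty=dp+\tau dq=d\nu-\theta q$ is a global smooth form. We have $f_\alpha-f^\infty=\theta q_\alpha$, where $q_\alpha$ is a smooth section of $V$ on $U_\alpha$ and $q_\alpha-q$ is holomorphic. Thus $s_{\alpha\beta}=q_\beta-q_\alpha$ and $\bar\partial q_\alpha=\bar\partial q$. $\Box$

Let $v\in V_b$ and $x\in T_b$ satisfy $\theta(x)v=0$. By (\ref{coc}) and the symmetry of $\theta(x)$, the number
$$\delta P(v;x)=\langle v,f_\alpha(x)\rangle=\langle v,d\nu(x)\rangle$$
is independent of all choices.

Put $\Lambda=A(F)\otimes_\Z\C$. Elements of $\Lambda^{\otimes k}$ are called tensors of degree $k$. The tensor $\bar w$ is obtained from $w$ by conjugating the coefficients.

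{\bf Definition 2.1.} A tuple $(v;x)=(v_1,...,v_k;x_1,...,x_k)$ with $v_i\in V_b$, $x_j\in T_b$ is \textit{admissible} if $\theta(x_j)v_i=0$ for all $i,j$. For $w=P_1\otimes...\otimes P_k$ and an admissible tuple set
$$\delta w(v;x)=\det\big(\delta P_i(v_i;x_j)\big),\qquad \ep(w)=\ep(P_1)\cup...\cup\ep(P_k)\in H^k(B,V^{\otimes k}),$$
and extend both maps to $\Lambda^{\otimes k}$ by linearity.

{\bf Definition 2.2.} A tensor $w$ is \textit{visible} if $\delta w(v;x)\ne0$ for some admissible tuple at a point of $B^\circ$. It is \textit{vertically visible} if the tuple can be chosen with $\theta(x_j)=0$ for some $j$.

{\bf Remark 2.1.} Let $g\geq2k$. At a point of $B^\circ$, the space of $x$ with $\theta(x)v_1=...=\theta(x)v_k=0$ is spanned by vectors for which $\theta(x)$ has rank at most one. So in Definition 2.2 all $\theta(x_j)$ may be taken of rank at most one, without changing $v$. Their common kernel then has dimension at least $k$, and by moving the $v_i$ inside it we can make them linearly independent. Admissible tuples over $B^\circ$ with independent $v_i$ form a vector bundle over an open subset of $V^{\oplus k}$, and so do those with $\theta(x_1)=0$. These varieties are irreducible. Therefore both notions can be tested over any nonempty open subset of $B^\circ$, and they do not depend on the model.

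{\bf Example 2.1.} Let $B$ be a smooth family of curves over a variety \'etale over $\cA$. If $P:B\to\cU$ is non-constant on these curves, then $P$ is vertically visible. Indeed, on vectors tangent to a curve $\delta P(v;\cdot)$ is the pull-back of the differential $v$.

The next statement is a form of Manin's theorem of the kernel \cite{man}.

{\bf Proposition 2.2.} Every point $P\in A(F)$ of infinite order is visible.

{\bf Proof.} Suppose that $P$ is not visible. Then $d\nu$ vanishes on $\ker\theta$, so locally on $B^\circ$ the function $\nu$ depends only on $\tau$. Moreover $d\nu(e\cdot e)\in\C e$ for all $e\in V^*$. The factor of proportionality is regular for $e\ne0$ and homogeneous of degree one, hence linear. This gives $d\nu=d\tau\,q$ for a holomorphic vector function $q$.

Differentiating, we get $\sum_jd\tau_{ij}\wedge dq_j=0$. By Cartan's lemma each $dq_j$ lies in the span of $d\tau_{i1},...,d\tau_{ig}$ for every $i$. Since $g\geq3$, it follows that $dq=0$. So $\nu=p+\tau q$ with unique constant complex vectors $p,q$. They define an element of $H_1(\cU_b,\C)/H_1(\cU_b,\Z)$ fixed by the monodromy group of $B^\circ$. This group has finite index in $Sp(2g,\Z)$, so it contains a matrix without the eigenvalue 1. Hence $p,q$ are rational and $P$ is a torsion point. $\Box$

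\section{Specialization to products}

{\bf Proposition 3.1.} Let $B$ be a projective model, $g>2k$, and $w$ a visible tensor of degree $k$. Then $\bar w$ is visible and $\ep(w)\ne0$.

{\bf Proof.} Choose an admissible tuple at $b\in B^\circ$ with independent $v_i$ and $\delta w(v;x)\ne0$. The $v_i$ and their conjugates span a real Hodge substructure of $H^1(\cU_b)$. So in a suitable real symplectic basis we have $\tau={\rm diag}(\tau',\tau'')$ and $z=(z',z'')$, where $\tau'$ has size $k$ and the $v_i$ span the same space as $dz'_1,...,dz'_k$. The group $Sp(2g,\Q)$ is dense in $Sp(2g,\R)$, and $B^\circ\to\cA$ is a submersion. After a small change of $(b,v,x)$ we may therefore assume that the basis is rational.

Block diagonal matrices in this basis give a morphism $\cA'\times\cA''\to\cA$, where $\cA'$ and $\cA''$ are moduli spaces of abelian varieties of dimensions $k$ and $g-k$ with a sufficiently divisible level. For some integer $N>0$ the formula $z\mapsto Nz'$ defines a homomorphism from the pull-back of $\cU$ to the universal family $\cU'$ over $\cA'$.

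Let $W^\circ$ be the component through $b$ of $B^\circ\times_\cA(\cA'\times\cA'')$. Embed it as an open subset in a smooth variety $W$ projective over $\cA'\times\overline{\cA''}$, where the bar denotes the Satake compactification. As $B$ is a projective model, we can arrange that the map to $B$ is regular on the whole part of $W$ over $\cA'\times\cA''$. Each $P\in A(F)$ gives a morphism $P':W\to\cU'$.

For $t$ in a dense Zariski open subset of $\cA'$ the fibres $W_t$ form a smooth projective family, and $W_t\cap W^\circ$ is dense in $W_t$. Moving $b$ in $W^\circ$, we may assume that it lies on such a fibre. At points of $W^\circ$ the tangent space of $W_t$ consists of the vectors $x\in T$ such that $\theta(x)$ kills all $dz'_i$. If $w=\sum c\,P_1\otimes...\otimes P_k$, define
$$\Phi_w:H^1(\cU'_t,\C)^{\otimes k}\to H^k(W_t,\C),\qquad \Phi_w(u_1\otimes...\otimes u_k)=\sum c\,P_1'^*u_1\cup...\cup P_k'^*u_k.$$
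On $(H^{1,0})^{\otimes k}$ the values of $\Phi_w$ are, up to a nonzero constant, the holomorphic forms $\delta w(v;\cdot)$. Hence $\Phi_w$ is nonzero there.

The map $\Phi_w$ is flat in $t$. Its kernel is thus invariant under the monodromy group, and under its Zariski closure $Sp(2k,\C)$. Some element of $Sp(2k,\C)$ takes $H^{1,0}$ to $H^{0,1}$, so $\Phi_w$ is nonzero on $(H^{0,1})^{\otimes k}$. By conjugation, there are $u_i\in H^{1,0}$ such that the holomorphic $k$-form
$$\omega=\Phi_{\bar w}(u_1\otimes...\otimes u_k)$$
is nonzero. This proves that $\bar w$ is visible.

Let $\Sigma$ be a general linear section of dimension $k$ of $\overline{\cA''}$. It misses the boundary, which has codimension $g-k>k$. Its preimage $W_\Sigma\subset W_t$ is smooth and projective, and it maps to $B$. The restriction of $\omega$ to $W_\Sigma$ is nonzero. To see this, take $k$ tangent vectors at a point of $W_t\cap W^\circ$ on which $\omega\neq0$, take a linear section which is transversal at the image of this point and tangent to the images of these vectors, and perturb it. By Hodge theory $\bar\omega$ is nonzero in $H^k(W_\Sigma,\cO)$.

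On $W_\Sigma$ the matrix $\tau'$ is constant and the $\partial/\partial z'_i$ are global sections of $V^*$. For each $P$, the corresponding components of the form in Proposition 2.1 are
$$\bar\partial q'=-(\tau'-\bar\tau')^{-1}d\bar\nu'.$$
So $\bar\omega$ is the contraction of the pull-back of $\ep(w)$ with $k$ constant combinations of the $\partial/\partial z'_i$. Therefore $\ep(w)\ne0$. $\Box$

We will need $\ep(w)$ to remain nonzero after several changes of the base.

{\bf Proposition 3.2.} Let $f:X'\to X$ be a projective surjective morphism of smooth varieties, $E$ a vector bundle on $X$, and $Z\subset X$ a closed subset of codimension greater than $k$. Then both maps
$$H^k(X,E)\to H^k(X',E)\to H^k(X'\setminus f^{-1}Z,E)$$
are injective.

{\bf Proof.} For the first map we may replace $X'$ by a resolution of a multisection, so that $f$ is generically finite. The composition
$$\omega_X\to\omega_X\otimes Rf_*\cO_{X'}\to Rf_*\omega_{X'}\to\omega_X$$
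of pull-back and trace is multiplication by $\deg f$. Thus $\cO_X$ is a direct summand of $Rf_*\cO_{X'}$.

For the second map let $r=\dim X'-\dim X$. By Koll\'ar's theorem \cite[Theorem 2.1]{kol} the sheaves $R^if_*\omega_{X'}$ are torsion free, so they vanish for $i>r$. Hence $Rf_*\omega_{X'}[r]$ is locally represented by a finite complex of vector bundles in degrees $\leq0$. By Grothendieck duality,
$$Rf_*\cO_{X'}=R\mathcal{H}om(Rf_*\omega_{X'}[r],\omega_X)$$
is locally represented by such a complex in degrees $\geq0$. The local cohomology of a vector bundle with supports in $Z$ vanishes in degrees $\leq k$. It follows that $H^k_{f^{-1}Z}(X',E)=\mathbb{H}^k_Z(X,E\otimes Rf_*\cO_{X'})=0$, which gives the injectivity. $\Box$

\section{Test systems}

Fix $k$ with $g>2k$ and a projective model $B$, and put $n=\dim B-\dim\cA$. The locus where $\theta$ has corank greater than $k$ maps onto a closed subset of $\cA$ of codimension greater than $k$ \cite[III.10.6]{har}. Let $B_k$ be the complement in $B$ of the preimage of this subset. Then
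\begin{equation}\label{ker}
\dim\ker\theta\leq n+k\quad\text{at every point of }B_k.
\end{equation}
Let $\Pi\to B_k$ be the bundle of $k$-tuples of lines $\cM_1,...,\cM_k\subset V^*$, and let $e_i$ denote a local generator of $\cM_i$. The projections $V\to\cM_i^*$ give an isomorphism
$$H^k(B_k,V^{\otimes k})=H^k(\Pi,\cM_1^*\otimes...\otimes\cM_k^*).$$

A smooth variety $X$ over $\Pi$ is called \textit{allowed} if it is obtained from $\Pi$ by finitely many steps of two kinds: passing to a smooth variety which is projective and surjective over the previous one, and deleting a closed subset of codimension greater than $k$. Denote by $\ep_X(w)$ the image of $\ep(w)$ in $H^k(X,\cM_1^*\otimes...\otimes\cM_k^*)$. Apply Proposition 3.1, and then Proposition 3.2 to $B\to\cA$ and to each step. We obtain
\begin{equation}\label{nz}
\ep_X(w)\neq0\quad\text{for every visible $w$ of degree $k$ and every allowed $X$.}
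\end{equation}
Note that any subspace of the generic fibre of a vector bundle on $X$ becomes a subbundle after a step of the first kind. One only has to resolve the corresponding rational section of a Grassmann bundle.

{\bf Definition 4.1.} A \textit{test system} consists of an allowed variety $X$, line subbundles $\cL_1,...,\cL_k\subset V$, and vector bundles $\cF_1,...,\cF_k$ of rank $k+1$ with maps $\cF_i\to T$, such that at every point of $X$
$$\theta(\cF_i)\cL_j=0\quad(j\ne i),\qquad\theta(\cF_i)\cL_i=\cM_i.$$
Here $T$ is still the tangent bundle of $B$, pulled back to $X$.

Given a test system, put $\cG_i=\cF_i\otimes\cL_i$. The map $\lambda_i(x\otimes v)=\theta(x)v$ gives an exact sequence of vector bundles
$$0\to\cG_i'\to\cG_i\to\cM_i\to0.$$
Let $\eta_i\in H^1(X,\cG'_i\otimes\cM_i^*)$ be its class. Nonzero elements $x_i\otimes v_i\in\cG_i'$, $i=1,...,k$, form an admissible tuple. So $\delta w$ defines a morphism
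$$\Delta_w:\cG'_1\otimes...\otimes\cG'_k\to\cO_X.$$

{\bf Proposition 4.1.} We have $\Delta_w(\eta_1\cup...\cup\eta_k)=(-1)^k\ep_X(w)$. In particular, if $w$ is visible, then $\Delta_w$ is nonzero and does not extend to $\cG_1\otimes...\otimes\cG_k$.

{\bf Proof.} For the formula we may take $w=P_1\otimes...\otimes P_k$ and expand the determinant. In a term given by a nontrivial permutation, some $x_i$ is paired with $v_j$, $j\ne i$. Since $\theta(\cF_i)\cL_j=0$, this term is defined for all $x_i\in\cF_i$. So it extends from $\cG_i'$ to $\cG_i$. The image of $\eta_i$ in $H^1(X,\cG_i\otimes\cM_i^*)$ is zero, and the term contributes nothing.

The remaining term is the tensor product of the maps $\delta P_i:\cG_i'\to\cO_X$. The forms $f_\alpha$ attached to $P_i$ give local extensions $f_\alpha:\cG_i\to\cO_X$ of $\delta P_i$. By (\ref{coc}) we have $f_\beta-f_\alpha=s_{\alpha\beta}\circ\lambda_i$. Let $\sigma_\alpha$ be local splittings of $\lambda_i$, so that $\eta_i=[\sigma_\beta-\sigma_\alpha]$. Then
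$$f_\beta\sigma_\beta-f_\alpha\sigma_\alpha=\delta P_i\circ(\sigma_\beta-\sigma_\alpha)+s_{\alpha\beta}|_{\cM_i}.$$
Thus $\delta P_i(\eta_i)$ is the image of $-\ep(P_i)$ in $H^1(X,\cM_i^*)$, and the formula follows by taking the cup product. The last assertion follows from (\ref{nz}), because a map which extends to $\cG_1\otimes...\otimes\cG_k$ kills $\eta_1\cup...\cup\eta_k$. $\Box$

We now show that the $\cF_i$ can be chosen one after another, subject to linear conditions. At the generic point of an allowed variety put
$$N_i=\{x\in T:\ \theta(x)\in e_i\cdot V^*\}.$$
This space has dimension $n+g$.

{\bf Proposition 4.2.} Let $a,c\geq0$ and $g\geq k^2+4k+a+c$. Let $X_0$ be allowed, and let $D$ be a subspace of dimension at most $a$ in the generic fibre of $V^*$ on $X_0$. Suppose that for each $i$, after $\cF_1,...,\cF_{i-1}$ have been constructed, we are given a subspace $N_i'\subset N_i$ of codimension at most $c$, which may depend on them. Then one can construct a test system over $X_0$ such that, at the generic point, $\cL_i\subset D^\perp$ and $\cF_i\subset N_i'$ for all $i$.

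{\bf Proof.} We modify $X=X_0$ by allowed steps without changing notation. First extend the span of $D,e_1,...,e_k$ to a subbundle $D_0\subset V^*$. It has rank at most $a+k$ and contains all $\cM_i$.

Suppose that we have constructed $\cF_j$ for $j<i$, together with a subbundle
$$D_{i-1}=D_0\oplus E_1\oplus...\oplus E_{i-1}\subset V^*,\qquad{\rm rk}\,E_j=k+1.$$
Each $x\in N_i'$ determines a unique $e'$ with
\begin{equation}\label{ee}
\theta(x)=e_i\cdot e'.
\end{equation}
Extend the space of pairs $(x,e_i\otimes e')$ to a subbundle $\mathcal N_i\subset T\oplus(\cM_i\otimes V^*)$. Its rank is at least $n+g-c$, and (\ref{ee}) holds on it everywhere by continuity. At each point the kernel of the second projection lies in $\ker\theta$. By (\ref{ker}), the map
\begin{equation}\label{pr}
\mathcal N_i\to\cM_i\otimes(V^*/D_{i-1})
\end{equation}
has at each point rank at least
$$(n+g-c)-(n+k)-(a+k)-(k-1)(k+1)\geq2k+1.$$

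Pass to the Grassmann bundle of $(k+1)$-dimensional subspaces of $\mathcal N_i$, and let $\cF_i$ be the tautological bundle. In each fibre, the subspaces which meet the kernel of (\ref{pr}) nontrivially have codimension at least $(2k+1)-k=k+1$. Delete this locus. The image of $\cF_i$ in $\cM_i\otimes V^*$ is now $\cM_i\otimes E_i$, where $E_i$ has rank $k+1$ and $D_i=D_{i-1}\oplus E_i$ is a subbundle. This completes the inductive step.

When all $\cF_i$ have been chosen, pass for each $i$ to the bundle of lines $\cL_i$ in the annihilator of $D_0\oplus\bigoplus_{j\ne i}E_j$. The locus where $E_i$ also kills $\cL_i$ has codimension $k+1$, and we delete it. For $x\in\cF_i$ and $v\in\cL_j$, equation (\ref{ee}) gives $\theta(x)v=e'(v)e_i$ with $e'\in E_i$. This is zero for $j\ne i$, and for $j=i$ it takes all values in $\cM_i$. $\Box$

{\bf Proposition 4.3.} Let $w$ be a visible tensor of degree $k$, and $g\geq k^2+4k+c$ with $c\geq0$.

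(a) For every subspace $N$ of codimension at most $c$ in the generic fibre of $T$, there is an admissible tuple at a general point of $B$ with all $x_i\in N$ and $\delta w(v;x)\ne0$.

(b) No regular $k$-form on the projective model $B$ with values in $(V^*)^{\otimes k}$ agrees with $\delta w$ on all admissible tuples over a dense open subset.

{\bf Proof.} Apply Proposition 4.2 with $X_0=\Pi$, $D=0$ and $N_i'=N_i\cap N$, taking $N=T$ for (b). Part (a) holds because $\Delta_w\ne0$. A form as in (b) would extend $\Delta_w$ to $\cG_1\otimes...\otimes\cG_k$. $\Box$

\section{Products of invariants and solvable descent}

{\bf Proposition 5.1.} Let $g\geq\gamma(k)$, and let $w,w'$ be visible tensors of degree $k$. Then $w\otimes w'$ is visible. If $w'$ is vertically visible, then so is $w\otimes w'$.

{\bf Proof.} Consider the pairs $(b,v')$, where $b\in B^\circ\cap B_k$ and $v'_1,...,v'_k\in V_b$ are independent. By Remark 2.1, for a general pair there is an admissible tuple $(v';u)$ with $\delta w'(v';u)\ne0$. The variety of triples $(b,v',(\cM_i))$ in which every $\cM_i$ kills every $v'_j$ is irreducible. It dominates the variety of pairs, and it dominates $\Pi$ because $g\geq2k$. So over a finite extension of $\C(\Pi)$ there is an admissible tuple $(v';u)$ with
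$$\delta w'(v';u)\ne0,\qquad e_i(v'_j)=0\quad\text{for all }i,j.$$
By Remark 2.1 we may assume that each $\theta(u_j)$ has rank at most one, and that $\theta(u_1)=0$ in the vertical case. Take an allowed $X_0$ over which these data are defined. Let $D$ be the sum of the images of the $\theta(u_j)$, so that $\dim D\leq k$.

Given $\cF_1,...,\cF_{i-1}$, define $N_i'$ by two groups of conditions on $x\in N_i$. The first is
\begin{equation}\label{c1}
\theta(x)v'_j=0,\qquad j=1,...,k.
\end{equation}
In the notation (\ref{ee}) these are the $k$ scalar equations $e'(v'_j)=0$. The second is
\begin{equation}\label{c2}
\delta w'(v';x_{i_1},...,x_{i_s},x,u_{j_1},...,u_{j_{k-s-1}})=0
\end{equation}
for all $s\geq0$, all $i_1<...<i_s<i$, all $x_{i_r}\in\cF_{i_r}$ and all $j_1<...<j_{k-s-1}$. The tuples in (\ref{c2}) are admissible by (\ref{c1}). The equations are linear in $x$, and their number is at most
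$$\sum_s\binom{i-1}{s}(k+1)^s\binom{k}{s+1}\leq2^k(k+2)^{k-1}.$$
By (\ref{gl}), Proposition 4.2 applies with $a=k$ and $c=k+2^k(k+2)^{k-1}$.

For the resulting test system $\Delta_w\neq0$. So at a general point there is an admissible tuple with $v_i\in\cL_i$, $x_i\in\cF_i$ and $\delta w(v;x)\ne0$. The combined tuple $(v,v';x,u)$ is admissible: $\theta(x_i)v'_j=0$ by (\ref{c1}), and $\theta(u_j)v_i=0$ because $\theta(u_j)$ is symmetric and $v_i\in D^\perp$.

Expand $\delta(w\otimes w')(v,v';x,u)$ by Laplace's rule. Every term in which $\delta w'$ receives some of the $x_i$ vanishes by (\ref{c2}), applied to the largest such $i$. Therefore
$$\delta(w\otimes w')(v,v';x,u)=\delta w(v;x)\,\delta w'(v';u)\ne0.$$
In the vertical case this tuple contains $u_1\in\ker\theta$. $\Box$

{\bf Proposition 5.2.} Let $g\geq g_\ell$, and let $G$ be a finite group of $K$-automorphisms of $F$ of derived length at most $\ell$. If $A(F)$ contains a visible point, then there is a visible $G$-invariant tensor of degree $2^\ell$. The same holds with ``vertically visible'' in place of ``visible''.

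{\bf Proof.} Choose subgroups $1=G_0\subset G_1\subset...\subset G_\ell=G$, each normal in the next with abelian quotient. We construct a visible $G_j$-invariant tensor $w_j$ of degree $2^j$, starting with the given point $w_0$.

Let $j<\ell$. Decompose $w_j=\sum_\chi w_\chi$ according to the characters of $G_{j+1}/G_j$. Since $\delta$ is linear, some $w_\chi$ is visible. The tensor $\overline{w_\chi}$ has character $\chi^{-1}$, and it is visible by Proposition 3.1. So $w_{j+1}=\overline{w_\chi}\otimes w_\chi$ is $G_{j+1}$-invariant. It is visible by Proposition 5.1, as $g\geq\gamma(2^j)$. If $w_j$ is vertically visible, we choose $w_\chi$ vertically visible, and then $w_{j+1}$ is so too. $\Box$

To use the resulting tensor we need the inequality
\begin{equation}\label{ineq}
g_\ell\geq k^2+4k+1\quad\text{for }k=2^\ell,
\end{equation}
which follows directly from (\ref{gl}), and a local statement about quotients.

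{\bf Proposition 5.3.} Let a finite group $G$ act over $\cA$ on an affine model $U$, with $U/G$ smooth. If $w$ is a $G$-invariant tensor of degree $k$, then there is a regular $(V^*)^{\otimes k}$-valued $k$-form on $U/G$ whose pull-back agrees with $\delta w$ on all admissible tuples.

{\bf Proof.} Since $H^1(U,V)=0$, the forms $f_\alpha$ of each point can be replaced by a single form on $U$. Wedge products of these forms give a regular form which agrees with $\delta w$ on admissible tuples. Its average over $G$ has the same property. An invariant regular form descends to a regular form on a smooth quotient. It is enough to check this at a general point of the branch divisor, where the quotient map is $(y_1,y_2,...)\mapsto(y_1^r,y_2,...)$. $\Box$

\section{Solvable coverings of curves}

{\bf Proposition 6.1.} Let $\cC\to M$ be a smooth projective family of connected curves with $\dim M=m$, and let $g\geq g_\ell+m$. Let $A_0$ be a very general principally polarized abelian variety of dimension $g$. Then every morphism to $A_0$ from an $\ell$-step solvable covering of a fibre of $\cC$ is constant. In particular, for $g\geq g_\ell$,
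$$A_0(\C(t)^{(\ell)})=A_0(\C).$$

{\bf Proof.} The family $\cC\to M$ is defined over a countable algebraically closed field $k_0\subset\C$. Take $A_0$ outside all proper subvarieties of $\cA$ defined over $k_0$, and suppose that a non-constant morphism exists. Spreading out over $k_0$, we get a variety $B_0$ which dominates $\cA$ and maps to $M$, a smooth projective family of curves $p:\cY\to B_0$, and morphisms
$$\cY\to\cY/G=\cZ=B_0\times_M\cC,\qquad P:\cY\to\cU.$$
Here $G$ has derived length at most $\ell$, and $P$ is non-constant on the fibres of $p$. After replacing $B_0$ and $M$ by subvarieties and generically finite covers, we may assume that $B_0\to\cA$ is \'etale, $M$ is smooth, $\cC\to M$ has a section, and the induced section of $\cZ$ lifts to $\sigma:B_0\to\cY$.

Put $F=\C(\cY)$. By Example 2.1 and Proposition 5.2 there is a vertically visible $G$-invariant tensor $w$ of degree $k=2^\ell$. Let $w_0$ be obtained from $w$ by replacing every point $Q$ with $Q\circ\sigma\circ p$. Then $\delta w_0$ vanishes whenever one of its tangent arguments lies in $\ker\theta=\ker dp$. Hence $w-w_0$ is visible.

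Fix $b\in B_0$ and an admissible tuple $(v;\xi)$ at $b$ with all $\xi_i$ in the kernel of $T_{B_0}\to T_M$. Each $\xi_i$ gives a vector field $(\xi_i,0)$ on $\cZ$ along the complete curve $\cZ_b$. Evaluate the local forms of Proposition 5.3 on $v$ and these fields. The resulting regular functions agree outside the branch points of $\cY_b\to\cZ_b$. So they define a regular function on $\cZ_b$, which must be constant. Its value at the image of $\sigma(b)$ is $\delta w(v;\sigma_*\xi)$, because $\sigma_*\xi_i$ maps to $(\xi_i,0)$. This is also the value of $\delta w_0$ on any lifts of the $\xi_i$.

It follows that $\delta(w-w_0)$ vanishes on all admissible tuples whose tangent vectors lie in $N=\ker(T_\cY\to T_\cC)$. But $N$ has codimension at most $m+1$. By (\ref{ineq}) this contradicts Proposition 4.3(a). $\Box$

{\bf Remark 6.1.} A lower bound on the dimension is necessary. A general principally polarized abelian variety of dimension at most 5 is the Prym variety of a double covering of a curve of genus at most 6. Such a curve has gonality at most 4. So the abelian variety receives a non-constant map from a 4-step solvable covering of $\PP^1$.

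{\bf Proposition 6.2.} For each $\ell$ there is $h_\ell$ with the following property. If $X$ is a very general curve of genus $h\geq h_\ell$ and $Y$ is an $\ell$-step solvable covering of $\PP^1$, then ${\rm Hom}(JY,JX)=0$. In particular, $Y$ does not dominate $X$.

{\bf Proof.} Take $A_0$ as in Proposition 6.1, and a smooth curve of some genus $h_0\geq2$ with a non-constant map to $A_0$. Put $h_\ell=2h_0$. Using double coverings, we find for each $h\geq h_\ell$ a curve $X_1$ of genus $h$ with a nonzero homomorphism $JX_1\to A_0$.

Suppose that the assertion fails for a curve $X$ whose moduli point is generic over $\overline\Q$. Since $JX$ is simple, we have a surjection $JY\to JX$. Spread it out over a variety dominating the moduli space of curves, and restrict to a general formal arc through $[X_1]$. After a finite base change we obtain, over $\C[[t]]$, a smooth curve with special fibre $X_1$, a stable curve with an action of the Galois group $G$ and special fibre $Y_1$, and a surjection between the Jacobians of their generic fibres.

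This surjection has a right inverse up to multiplication by a nonzero integer. Both homomorphisms extend to N\'eron models \cite{blr}, so ${\rm Pic}^0(Y_1)\to JX_1$ is surjective. It kills the toric part. Therefore the normalization $Y'$ of some component of $Y_1$ has a non-constant map to $A_0$.

The reduced connected curve $Y_1/G$ is a flat limit of rational curves, so its components are rational. Hence $Y'$ is a Galois covering of $\PP^1$ whose group is a subquotient of $G$. This contradicts the choice of $A_0$. $\Box$

\section{Mordell--Weil groups over solvable extensions}

{\bf Proposition 7.1.} Let $g\geq g_\ell$, let $S$ be any smooth projective complex variety, and put $L=\C(\cA\times S)$. Then $A(L^{(\ell)})$ is finite. In particular, $A(K^{(\ell)})$ is finite.

{\bf Proof.} Suppose that $A(L^{(\ell)})$ has a point of infinite order. It is defined over a finite Galois extension $F/L$ whose group $G$ has derived length at most $\ell$. By Propositions 2.2 and 5.2 there is a visible $G$-invariant tensor $w$ of degree $k=2^\ell$.

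The tangent bundle of $\cA\times S$ is $S^2V^*\oplus T_S$. In the bundle $(V^*)^{\otimes k}\otimes\Omega^k_{\cA\times S}$ consider the subbundle $\mathcal I$ of forms which vanish on all admissible tuples. It is associated with a subrepresentation of the reductive group $GL(g)\times GL(\dim S)$, so it has a complementary subbundle $\mathcal I'$.

Outside a closed subset of $\cA\times S$ of codimension at least 2, the normalization of $\cA\times S$ in $F$ is smooth. There Proposition 5.3 gives local regular forms which induce $\delta w$. On overlaps they differ by sections of $\mathcal I$. Their projections to $\mathcal I'$ therefore glue, and by Hartogs' theorem the result extends to $\cA\times S$. Its pull-back to a projective model of $F$ dominating $\cA\times S$ contradicts Proposition 4.3(b), which applies by (\ref{ineq}).

So $A(L^{(\ell)})$ is a torsion group. The image of the absolute Galois group of $L$ in the automorphism group of the torsion subgroup $(\Q/\Z)^{2g}$ contains the level 3 subgroup $\Gamma\subset Sp(2g,\Z)$. Hence $A(L^{(\ell)})$ is fixed by the $\ell$-th derived subgroup of $\Gamma$. This subgroup is Zariski dense in $Sp(2g,\C)$, because $\Gamma$ is dense and $Sp(2g,\C)$ is perfect. It thus contains a matrix without the eigenvalue 1, and such a matrix has finitely many fixed points in $(\Q/\Z)^{2g}$. $\Box$

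{\bf Proposition 7.2.} Let $L=\Q(t_1,...,t_n)$ with $n=g_\ell(g_\ell+1)/2$, or let $L=\C(t)$. Then there is a nonzero abelian variety $A_1$ over $L$ such that $A_1(L^{(\ell)})$ is finite.

{\bf Proof.} Take $g=g_\ell$. The family $\cU\to\cA$ is defined over $\Q(e^{2\pi i/3})$. So $A$ is defined over a subfield $K_0\subset K$ which is finite over $L=\Q(t_1,...,t_n)$. Let $A_1$ be the Weil restriction of $A$ from $K_0$ to $L$. The algebra $K_0\otimes_LL^{(\ell)}$ is a finite product of fields, each of which embeds in $K^{(\ell)}$ over $K_0$. By Proposition 7.1 the group $A_1(L^{(\ell)})=A(K_0\otimes_LL^{(\ell)})$ is finite.

Now let $L=\C(t)$, and let $\C(s)/\C(t)$ be the icosahedral extension of degree 60. Its Galois group is simple and non-abelian, so $\C(s)\otimes_LL^{(\ell)}$ is a field, contained in $\C(s)^{(\ell)}$. Take $A_0$ as in Proposition 6.1, and let $R$ be its Weil restriction from $\C(s)$ to $L$. Then $R(L^{(\ell)})=A_0(\C)$, and the norm $R\to A_0$ acts on this group as multiplication by 60. The identity component of the kernel of the norm is the required $A_1$. $\Box$

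\end{document}
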